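\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Ram}{\operatorname{Ram}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Subadjunction in large characteristic]{On Subadjunction in Every Dimension\\ in Large Characteristic}
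\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Kawamata's subadjunction formula in characteristic $p$ for log canonical centers of any dimension and codimension, when $p$ is large in terms of the dimension, the multiplicity and the Cartier index of the pair. None of these three invariants can be omitted. We do not assume $F$-purity, nor resolution of singularities or the minimal model program in characteristic $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Over the complex numbers, Kawamata's subadjunction theorem says that $K_X+\Delta$ restricts on a minimal log canonical center $W$ to a divisor $K_W+\Delta_W$ with $(W,\Delta_W)$ Kawamata log terminal (see \cite{Kaw97}, \cite{Kaw98}, \cite{FG12} and \cite{BFMT25}). Its proof needs Hodge theory and vanishing theorems, and neither is available in characteristic $p$.

Das and Hacon \cite{DH16} proved the formula for curves on $\Q$-factorial Kawamata log terminal $3$-folds, when $p$ exceeds an explicit constant depending on the coefficients of $\Delta$. In that case the divisor over $W$ is fibered in rational curves, so one can use $\overline{\mathcal M}_{0,n}$, as in \cite{Kaw97} and \cite{CTX15}. They also showed that these centers are normal; see \cite{AP23} for general $3$-folds. Canonical bundle formulas have since been proved in relative dimension one \cite{Wit21}, and over curves when the minimal model program is available \cite{Ben23}; see also \cite{Jia25}. In arbitrary dimension there is Schwede's $F$-adjunction for centers of $F$-purity (\cite{Sch09}, \cite{DS17}). However, a log canonical pair need not be $F$-pure, no matter how large $p$ is, as the cone over a supersingular plane cubic shows.

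Here we treat centers of every dimension and codimension. We say that a pair $(X,\Delta)$ has \emph{type $(n,e,N)$} at a point $y$, not necessarily closed, if $\OO_{X,y}$ has dimension at most $n$ and multiplicity at most $e$, and $N(K_X+\Delta)$ is Cartier at $y$.

\begin{maintheorem}[Theorem \ref{adjunction}]
Given $n,e,N$, there is a number $p_0$ with the following property. Let $(X,\Delta)$ be a pair in characteristic $p>p_0$, and $W$ a log canonical center with normalization $W^\nu$. Assume that $(X,\Delta)$ has type $(n,e,N)$ at the generic point of $W$.
\begin{enumerate}
\item We have $(K_X+\Delta)|_{W^\nu}\sim_\Q K_{W^\nu}+B_W+M_W$, where $B_W\geq0$ and $M_W$ is the trace of a b-semiample b-divisor.
\item If $(X,\Delta)$ is log canonical and has type $(n,e,N)$ at every point of $W$, and $W$ is minimal, then $(W^\nu,B_W+M'_W)$ is Kawamata log terminal for some effective $M'_W\sim_\Q M_W$.
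\end{enumerate}
\end{maintheorem}

The hypotheses are local and numerical. In particular $X$, $\Delta$ and $W$ need not lie in a bounded family or lift to characteristic $0$. For smooth varieties the result takes the following form.

\begin{maintheorem}[Corollary \ref{smooth}]
Let $I\subset[0,1]\cap\Q$ be a DCC set. Let $(X,\Delta)$ be a log canonical pair with $X$ smooth of dimension $n$ and the coefficients of $\Delta$ in $I$. If $p>p_0(n,I)$, then every minimal log canonical center $W$ satisfies $(K_X+\Delta)|_{W^\nu}\sim_\Q K_{W^\nu}+\Delta_W$ for a Kawamata log terminal pair $(W^\nu,\Delta_W)$.
\end{maintheorem}

Examples \ref{ex1} and \ref{ex2} show that $p_0$ must depend on each of $n$, $e$ and $N$. Unlike the bound of \cite{DH16}, ours is not explicit. We do not decide whether $e$ is needed when $X$ is Kawamata log terminal, and we do not study the normality of $W$.

The following criterion takes the place of a vanishing theorem. Here $\Phi_q$ is the Frobenius trace of the pair, for a power $q$ of $p$.

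\begin{maintheorem}[Theorem \ref{criterion}, Lemma \ref{ideal}]
Let $(X,\Delta)$ have type $(n,e,N)$ at $y$, and let $p>p_0(n,e,N)$. Then $(X,\Delta)$ is log canonical at $y$ if and only if, on an \'etale neighborhood of $y$, some nonzero ideal $J$ satisfies $J\subset\Phi_q(J^q)$ for some $q$.
\end{maintheorem}

Note that $J^q$ is the ordinary power. With the Frobenius power in its place, the condition would be $F$-purity.

We argue with a limit of singularities whose characteristics tend to infinity, following \cite{dFM09} and \cite{BHMM12}. The idea of controlling a sequence through one divisor over its limit comes from \cite{Kol08} and \cite{dFEM10}. It gives us a log canonical place over $W$ whose generic fiber is, up to a tame cover, pulled back from a family defined over a number field. The moduli part of that family is semiample by \cite{BFMT25}. The Frobenius trace, used in the spirit of \cite{HW02} and \cite{Sch09}, then supplies the inversion of adjunction, the effectivity of $B_W$ and the Bertini theorem that we need.

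We work over an algebraically closed field $k$ of characteristic $p>0$, and our terminology follows \cite{Kol13}. A \emph{pair} is a normal variety $X$ with an effective $\Q$-divisor $\Delta$ such that $K_X+\Delta$ is $\Q$-Cartier. We write $A_\Delta$ for its log discrepancy, LC for log canonical and KLT for Kawamata log terminal. These conditions are tested on all divisors over $X$. An \emph{LC center} is the center of a divisor with $A_\Delta=0$, at whose generic point the pair is LC. Such a divisor is an \emph{LC place}.

\section{Properties of Log Canonical Places}
This section collects the valuative facts that hold in every characteristic.

A \emph{function field} is a finitely generated extension $L$ of $k$. A \emph{form of weight $N$} on $L$ is a nonzero element $\omega$ of $(\det\Omega_{L/k})^{\otimes N}$, where $N$ is always prime to $p$. A \emph{volume form} is a form of weight $1$. A \emph{divisorial valuation} is a positive rational multiple of $\ord_E$, for a prime divisor $E$ on a normal model. We put $A_\omega(\ord_E)=1+\ord_E(\omega)/N$ and extend this by homogeneity. If $\dv\omega=-N\Delta$ on $X$, then $A_\omega=A_\Delta$ on valuations centered on $X$. For a finite separable extension $L'/L$ we have
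\begin{equation}\label{tame}
A_\omega(w)\geq A_\omega(w|_L),\quad\text{with equality if $w$ is tamely ramified over $L$.}
\end{equation}
In particular equality holds if $[L':L]<p$.

Let $q>1$ be a power of $p$ with $q\equiv1\bmod N$, and let $C$ be the corresponding iterate of the Cartier operator. Define $\Phi=\Phi^\omega_q:L\to L$ by
\[
\Phi(x)\,\eta=C\big(x\,\eta^q/\omega^{(q-1)/N}\big),
\]
where $\eta$ is any volume form. This map is \emph{$q^{-1}$-linear}, that is, it is additive and $\Phi(a^qx)=a\Phi(x)$. It is compatible with finite separable extensions. It does not change if $\omega$ is replaced by a power whose weight divides $q-1$, and $\Phi^{\omega/\psi}(x)=\Phi^\omega(\psi^{(q-1)/N}x)$. The formula for $C$ in coordinates at a general point of a divisor gives
\begin{equation}\label{basic}
v(\Phi(x))\geq\frac{v(x)-(q-1)A_\omega(v)}{q}
\end{equation}
for every divisorial valuation $v$. Hence $\Phi$ preserves $\OO_X$ when $\dv\omega\leq0$ on $X$. If $A_\omega(v)=0$, then $\omega$ has a residue $\theta$, which is a form of weight $N$ on the residue field $\kappa(v)$. Since $C$ commutes with residues, $\Phi^\omega$ then induces $\Phi^\theta$ on $\kappa(v)$.

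\begin{lemma}\label{easy}
Assume that $A_\omega(v)=0$, and let $\theta$ be the residue. Let $w$ be a divisorial valuation of $\kappa(v)$, let $\Lambda$ be a finite subset of the valuation ring of $v$, and let $c>0$. Then there is a divisorial valuation $\tilde w$ of $L$ such that $A_\omega(\tilde w)=A_\theta(w)$ and, for $a\in\Lambda$,
\[
\tilde w(a)=w(\bar a)\ \text{ if }\bar a\neq0,\qquad \tilde w(a)>c\ \text{ if }\bar a=0.
\]
\end{lemma}

\begin{proof}
We may assume that $v$ and $w$ have value group $\mathbb Z$. On a sufficiently high model, their composite is centered at a point of codimension $2$. By resolution of excellent surfaces we may assume that this point is regular, with parameters $z_1,z_2$, that $v=\ord_{z_1}$ and $w=\ord_{z_2}$, and that $\omega$ and the nonzero elements of $\Lambda$ have divisors supported on $z_1z_2=0$. The monomial valuation with weights $(l,1)$, for $l\gg0$, has the required properties.
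\end{proof}

For a module $V$ inside a field, $V^q$ denotes the module generated by all products of $q$ elements of $V$.

\begin{definition}
Let $(R,\m)$ be a local ring of a normal variety and $\Phi:R\to R$ a $q^{-1}$-linear map. For an ideal $I$ put $T(I)=\Phi(I^q)$. We call $\Phi$ \emph{persistent} if the decreasing sequence of ideals $T^j(R)$ does not tend to $0$ in the $\m$-adic topology.
\end{definition}

The map $\Phi$ extends uniquely to $\hat R$ and to local \'etale extensions of $R$, and $T$ commutes with extension of ideals. So persistence can be tested on any of these rings.

\begin{lemma}\label{ideal}
The map $\Phi$ is persistent if and only if there are a local \'etale extension $R\to R'$ and a nonzero ideal $J\subset R'$ with $J\subset\Phi(J^q)$. If $R=\OO_{X,y}$, $\dv\omega=-N\Delta$ near $y$, and $\Phi^\omega_q$ is persistent, then $(X,\Delta)$ is LC in a neighborhood of $y$.
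\end{lemma}

\begin{proof}
Such an ideal $J$ lies in every $T^j(R')$, so $\Phi$ is persistent.

Conversely, assume that $\Phi$ is persistent, and put $I=\bigcap_jT^j(\hat R)$. By Chevalley's lemma, for every $l$ we have $T^j(\hat R)\subset I+\m^l$ for $j\gg0$. Thus $I\neq0$. Also, for $j\gg0$,
\[
I\subset T^{j+1}(\hat R)\subset T\big(I+(\m^l)^{[q]}\big)\subset T(I)+\m^l,
\]
and so $I\subset T(I)$. Let $z_1\neq0,z_2,\dots,z_s$ generate $I$, and let $b_1,\dots,b_t$ generate $R$ over its subring of $q$-th powers. The inclusion $I\subset T(I)$ says that the equations
\[
\sum_{|\alpha|=q}c_{j\alpha}z^\alpha=\sum_lb_ly_{jl}^q,\qquad z_j=\sum_l\Phi(b_l)y_{jl}\qquad(1\leq j\leq s)
\]
hold for some $c_{j\alpha},y_{jl}\in\hat R$. These are polynomial equations in $z,c,y$ with coefficients in $R$. By Artin approximation \cite{Art69} they have a solution with $z_1\neq0$ in some $R'$, and we take $J=(z_1,\dots,z_s)$.

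For the last assertion, note that the inclusion $J\subset\Phi(J^q)$ spreads to an \'etale neighborhood of $y$. For $w$ centered there, \eqref{basic} gives $w(J)\geq w(J)-(1-1/q)A_\omega(w)$. Hence $A_\omega(w)\geq0$.
\end{proof}

\begin{lemma}\label{lift}
Assume that $\Phi=\Phi^\omega_q$ preserves $R$. Let $v$ be a divisorial valuation centered at $\m$ with $A_\omega(v)=0$, and let $\theta$ be the residue. If a nonzero finite dimensional $R/\m$-subspace $V\subset\kappa(v)$ satisfies $V\subset\Phi^\theta_q(V^q)$, then $\Phi$ is persistent.
\end{lemma}

\begin{proof}
Choose $h\in R$ such that every element of $V$ is the residue of $x/h$ for some $x$ in the ideal $\mathfrak a=\{x\in R:v(x)\geq v(h)\}$. For an ideal $I\subset\mathfrak a$, let $\bar I\subset\kappa(v)$ be the space of residues of $h^{-1}I$. By \eqref{basic} we have $T(I)\subset\mathfrak a$ and $\overline{T(I)}=\Phi^\theta_q(\bar I^q)$. So $V\subset\overline{T^j(\mathfrak a)}$ for all $j$. Every $T^j(R)$ therefore contains an element of value $v(h)$, and is not contained in $\m^l$ once $l\,v(\m)>v(h)$.
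\end{proof}

We call $(Y,\Sigma)$ \emph{toroidal} if it is \'etale locally a localization of a toric variety with its reduced boundary.

\begin{lemma}\label{toric}
Let $S$ be a function field or the ring of a divisorial valuation. Let $Y$ be an integral scheme, flat and projective over $S$, with $(Y,\Sigma)$ toroidal. Let $\theta$ be a form of weight $N$ on its function field with $Z:=\dv\theta+N\Sigma\geq0$, and let $q\equiv 1\bmod N$. Then some nonzero finite $S$-module $V$ of rational functions on $Y$ satisfies $V\subset\Phi^\theta_q(V^q)$.
\end{lemma}

\begin{proof}
\'Etale locally $\OO_Y(K_Y+\Sigma)$ is generated by the invariant logarithmic volume form $\zeta$. We have $\Phi^\zeta(\OO_Y)\subset\OO_Y$ and $\Phi^\zeta(1)=1$. Write $\theta=y\zeta^N$, so that $\dv y=Z$ and $\Phi^\theta(y^{(q-1)/N}x)=\Phi^\zeta(x)$. Thus $\Phi^\theta$ gives a surjection
\[
\mathrm{Fr}_*\OO_Y\big(-\tfrac{q-1}{N}Z\big)\to\OO_Y,
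\]
where $\mathrm{Fr}$ is the $q$-th power Frobenius. Twist it by $lH$, where $H$ is ample and $l\gg0$. By Serre vanishing it remains surjective on global sections. Moreover $H^0(qlH)=H^0(lH)^q$. So we can take $V=H^0(Y,lH)$.
\end{proof}

\section{Frobenius Criterion and Log Canonical Centers}
We now construct LC places of bounded complexity and deduce the Frobenius criterion from them.

Fix a nonprincipal ultrafilter on the positive integers; ``almost all $i$'' refers to it. Let $K_i$ be function fields over algebraically closed fields $k_i$ of characteristics $p_i\to\infty$. Their ultraproduct $K$ has characteristic $0$. An object of finite type over $K$, say $F$, specializes to objects $F_i$ over $K_i$. Integrality, smoothness, normal crossings, birationality and identities between divisors pass to almost all $i$ (see \cite{vdDS84} and \cite[Section 3]{BHMM12}).

A sequence $f_i\in K_i[[x]]$, where $x=(x_1,\dots,x_c)$, has a coefficientwise \emph{limit} $f\in K[[x]]$. Let $u=\ord_E$, where $E$ is a divisor over $\A^c_K$ centered at the origin. It specializes to valuations $u_i=\ord_{E_i}$ with the same log discrepancy $A(u)$ over affine space. By truncating the series we see that $u_i(f_i)=u(f)$ for almost all $i$ if $f\neq0$, and that $u_i(f_i)\to\infty$ if $f=0$.

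Fix $N$. We call a monic polynomial $P$ over a power series ring \emph{admissible} if $P(0)\neq0$ and the following holds. Let $\varphi$ be a root of $P$, and let $v$ extend the order along a prime divisor to the field generated by $\varphi$, with ramification index $\rho$. Then $v(\varphi)\geq N(1-1/\rho)$.

\begin{lemma}\label{admissible}
Let $P_i\in K_i[[x]][t]$ be admissible polynomials of degree $e$, with limit $P$. If $P(0)\neq0$, then $P$ is admissible.
\end{lemma}

\begin{proof}
We may assume that $p_i>e$, so that all ramification is tame.

\textbf{Case I:} $c\leq2$. For each irreducible factor of $P_i$, counted with multiplicity, take the normalization of $K_i[[x]]$ in the corresponding field. The product $B_i$ of these rings is free of rank $e$, and it has an element $\varphi_i$ with characteristic polynomial $P_i$. Admissibility says that $\varphi_iz^N\in B_i$ for every $z$ in the trace dual $B_i^\vee$. It also implies that $\delta_i^N$ divides $P_i(0)$, where $\delta_i$ is the discriminant of $B_i$.

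Taking limits of structure constants, we get a free $K[[x]]$-algebra $B$ and an element $\varphi\in B$ with characteristic polynomial $P$. The discriminant of $B$ divides $P(0)$. So it is nonzero, and $B$ is reduced. The dual basis is given by Cramer's rule, hence $\varphi z^N\in B$ for every $z\in B^\vee$. The trace dual of the normalization of $B$ is contained in $B^\vee$. Thus $\dv\varphi\geq N\Ram$ on this normalization, where $\Ram$ is the ramification divisor. Ramification indices can only decrease on passing to the subfield generated by $\varphi$, so $P$ is admissible.

\textbf{Case II:} $c>2$. Let $g_i$ be a reduced equation of $P_i(0)$. Let $g$ be a reduced equation of the product of $P(0)$ and the discriminant of the squarefree part of $P$. After a linear change of coordinates we may take $g$ and almost all $g_i$ to be Weierstrass polynomials in $x_1$ of bounded degree. They are reduced and $p_i\to\infty$, so their discriminants are nonzero series in $x_2,\dots,x_c$.

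Choose lines $\ell_i$ through the origin of the $(x_2,\dots,x_c)$-space, such that the discriminant of $g_i$ is nonzero on $\ell_i$ and that of $g$ is nonzero on the limit line $\ell$. This only requires avoiding two hypersurfaces over the infinite field $K_i$. Let $\Pi_i$ and $\Pi$ be the planes spanned by these lines and the $x_1$-axis. Away from the origin, $\Pi_i$ meets $g_i=0$ transversally at regular points. The same holds for $\Pi$ and $g=0$, and $\Pi$ meets every component of $g=0$ in a curve.

By admissibility and purity, the roots of $P_i$ are unramified outside $g_i=0$. Let $\OO$ be the strict henselization of $K_i[[x]]$ at the generic point of a curve in $\Pi_i\cap\{g_i=0\}$. By Abhyankar's lemma each root lies in $\OO[g_i^{1/r}]$, for some $r$ prime to $p_i$. It divides $P_i(0)$, so it is a unit times a power of $g_i^{1/r}$. Its ramification index is the size of its $\mu_r$-orbit. Restriction to $\Pi_i$ preserves the exponent and does not enlarge the orbit. Hence $P_i|_{\Pi_i}$ is admissible, and by Case I so is $P|_\Pi$.

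The same description applies to the roots of $P$ along $\Pi\cap\{g=0\}$. Here the differences of distinct roots are also units times powers of $g^{1/r}$. So restriction to $\Pi$ preserves both the exponents and the orbit sizes, and $P$ is admissible.
\end{proof}

\begin{setup}\label{setup}
Let $(X_i,\Delta_i)$ be pairs over $k_i$, and let $y_i\in X_i$. Assume that $R_i=\OO_{X_i,y_i}$ has dimension $c\geq1$, multiplicity $e$ and residue field $K_i$. Assume that $\dv\omega_i=-N\Delta_i$ near $y_i$, for a form $\omega_i$ of weight $N$.

Let $x_1,\dots,x_c$ generate a minimal reduction of the maximal ideal. Lift a separating transcendence basis of $K_i$ to $R_i$ and apply Hensel's lemma. After passing to an \'etale neighborhood with the same completion, we may then assume that $K_i\subset R_i$. This changes neither the divisorial valuations centered at $y_i$ nor their residue fields. The normal domain $\hat R_i$ is finite of degree $e<p_i$ over $K_i[[x]]$. Choose a volume form $\eta_i$ on $K_i$ and put
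\[
\varphi_i=(\eta_i\wedge dx)^N/\omega_i,\qquad dx=dx_1\wedge\dots\wedge dx_c.
\]
Then $\dv\varphi_i=N(\Ram+\Delta_i)$. So $\varphi_i\in R_i$, and its characteristic polynomial $P_i$ over $K_i[[x]]$ is admissible. If $v$ is divisorial and centered at $y_i$, and $u=v|_{K_i(x)}$, then \eqref{tame} gives
\begin{equation}\label{discrepancy}
A_{\Delta_i}(v)=A(u)-v(\varphi_i)/N.
\end{equation}

Let $P$ be the limit of the $P_i$, and suppose that $P(0)\neq0$. For a root $\varphi$ of $P$, let $X_\varphi$ be the normalization of $\Spec K[[x]][\varphi]$. Put $\Delta_\varphi=\frac1N\dv\varphi-\Ram$. This divisor is effective by Lemma \ref{admissible}, and the analog of \eqref{discrepancy} holds for it. We say that the sequence has an \emph{LC limit} if $P(0)\neq0$ and all the pairs $(X_\varphi,\Delta_\varphi)$ are LC. These are excellent schemes over $\Q$, so they have projective log resolutions \cite{Tem18}.
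\end{setup}

\begin{lemma}\label{limit}
If every $(X_i,\Delta_i)$ is LC at $y_i$, then the sequence has an LC limit.
\end{lemma}

\begin{proof}
Apply \eqref{discrepancy} to the extensions of the order of vanishing at the origin. It shows that $P_i(0)$ has order at most $eNc$. So $P(0)\neq0$.

Let $v$ be a divisorial valuation centered at the closed point of $X_\varphi$. We may scale it so that it extends $u=\ord_E$, for a divisor $E$ over the origin of $\A^c_K$. For almost all $i$, the Newton polygon of $P_i$ with respect to $u_i$ equals that of $P$ with respect to $u$. Hence $v(\varphi)=v_i(\varphi_i)$ for some extension $v_i$ of $u_i$ to $\hat R_i$, and $A_{\Delta_\varphi}(v)=A_{\Delta_i}(v_i)\geq0$. A log resolution shows that it suffices to test valuations centered at the closed point.
\end{proof}

Let $F$ be a normal projective $K$-variety and $\theta$ a form of weight $N'$ on $F$, relative to $K$. We call $(F,\theta)$ a \emph{Calabi--Yau model} if $-\frac1{N'}\dv\theta$ is effective and defines an LC pair on $F$. For a volume form $\eta$ on $K_i$, we get a form $\eta^{N'}\wedge\theta_i$ on the function field $K_i(F_i)$.

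\begin{proposition}\label{place}
Assume that the sequence has an LC limit. Then there are a rational number $\gamma\geq0$, a nonconstant product $\psi$ of linear forms in $x$ with integer coefficients, and a Calabi--Yau model $(F,\theta)$ of some weight $N'$, with the following properties. Put $\Delta'_i=\Delta_i+\gamma\dv\psi$ and $\omega'_i=\omega_i^{N'/N}/\psi^{N'\gamma}$. Then for almost all $i$:
\begin{enumerate}
\item Some divisorial valuation $v_i$ centered at $y_i$ has $A_{\Delta'_i}(v_i)=0$.
\item The field $\kappa(v_i)$ is an extension of $K_i(F_i)$ of degree at most $e$. The residue of $\omega'_i$ is $\eta^{N'}\wedge\theta_i$, for a volume form $\eta$ on $K_i$.
\item The map $\Phi^{\omega'_i}_q$ is persistent for $q\equiv1\bmod N'$. In particular $(X_i,\Delta'_i)$ is LC near $y_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\gamma_0$ be the smallest LC threshold of the ideal $(x)$ on the finitely many pairs $(X_\varphi,\Delta_\varphi)$. Let $\psi$ be a product of $r>\gamma_0$ general linear forms, and put $\gamma=\gamma_0/r$. Apply Bertini's theorem to the strata of the closed fibers of log resolutions. It shows that all the pairs $(X_\varphi,\Delta'_\varphi=\Delta_\varphi+\gamma\dv\psi)$ are LC. One of them has an LC place centered at its closed point, which extends some $u=\ord_E$. Take $N'$ divisible by $N$ and by the denominator of $\gamma$.

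(1) Let $v_i$ be an extension of $u_i$ to $\hat R_i$ with $v_i(\varphi_i)$ maximal. Comparing Newton polygons, we get $v_i(\varphi_i)=N(A(u)-\gamma u(\psi))$ for almost all $i$. This is (1).

(2) Define $v(z)=\lim v_i(z_i)\in\frac1{e!}\mathbb Z\cup\{\infty\}$ on the ultraproduct of the rings $K_i[[x]][\varphi_i]$. The quotient of this ring by the prime ideal $\{v=\infty\}$ is $K[[x]][\varphi]$, for a root $\varphi$ of $P$. The induced valuation $v$ extends $u$. By (1) it is an LC place of $(X_\varphi,\Delta'_\varphi)$. Taking residues of quotients termwise embeds $\kappa(v)$ into the ultraproduct of the $\kappa(v_i)$, compatibly with the function fields of $E$ and the $E_i$. Let $\theta$ be the residue along $v$ of $(dx)^{N'}/\varphi'$, where $\varphi'=\varphi^{N'/N}\psi^{N'\gamma}$.

We claim that $\kappa(v)$ has a model $F$ such that $(F,\theta)$ is a Calabi--Yau model. Let $\pi:Y\to X_\varphi$ be a projective log resolution on which $v$ appears as a divisor. Write
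\[
K_Y+\Delta^+=\pi^*(K_{X_\varphi}+\Delta'_\varphi)+\Delta^-,
\]
where $\Delta^+$ and $\Delta^-$ are effective without common components. Then $\Delta^-$ is exceptional, because $\Delta'_\varphi\geq0$. Let $H$ be $\pi$-ample, and let $\delta>0$ be small and rational. Absorb a small multiple of $\Delta^+$ into $\delta H$. By the finite generation of KLT adjoint rings over excellent $\Q$-schemes with a dualizing complex \cite[Theorem B]{LM22}, the divisor $K_Y+\Delta^++\delta H\sim_\Q\Delta^-+\delta H$ has an ample model $Y'$ over $X_\varphi$.

The birational contraction $Y\dashrightarrow Y'$ is an isomorphism outside $\Supp\Delta^-$. Choose a Cartier divisor $G$ with $H\leq\pi^*G$. Since $\Delta^-$ is exceptional, the fixed part of $l(\Delta^-+\delta H)$ is at least $l(\Delta^--\delta(\pi^*G-H))$. So for small $\delta$ every component of $\Delta^-$ is contracted, and the crepant boundary on $Y'$ is effective. Let $F$ be the normalization of the divisor of $v$ on $Y'$. The different on $F$ is $-\frac1{N'}\dv\theta$. It is effective and LC by adjunction \cite[Section 4.1]{Kol13}, which proves the claim.

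The embedding of $\kappa(v)$ gives $\kappa(v_i)$-points of $F_i$ that lie over the generic points of $E_i$. Hence $K_i(E_i)\subset K_i(F_i)\subset\kappa(v_i)$, and the total degree is at most $e$. To compare the forms, write $dx=z^{A(u)}\frac{dz}z\wedge\xi$, where $z\in K(x)$ is a uniformizer of $u$ and $\xi$ is regular at the generic point of $E$. Up to the $N'$-th power of a ramification index, $\theta$ is the product of $(\xi|_E)^{N'}$ and the residue of $z^{N'A(u)}/\varphi'$. Apart from the factor $\eta_i^{N'}$, the specialization of this formula computes the residue of $\omega'_i$. We absorb the constants into $\eta$ and obtain (2).

(3) Specialize a log resolution of $(F,\dv\theta)$, and apply Lemma \ref{toric} with $S=K_i$. We get a subspace $V\subset K_i(F_i)\subset\kappa(v_i)$ as in Lemma \ref{lift}. Now (3) follows from Lemmas \ref{lift} and \ref{ideal}.
\end{proof}

\begin{theorem}[Frobenius Criterion]\label{criterion}
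Given $n,e,N$, there is a number $p_0$ with the following property. Let $p>p_0$, let $(X,\Delta)$ have type $(n,e,N)$ at a non-generic point $y$, and let $\dv\omega=-N\Delta$ near $y$.
\begin{enumerate}
\item The pair is LC at $y$ if and only if $\Phi^\omega_q$ is persistent on $\OO_{X,y}$ for some $q$.
\item If it is LC at $y$ and $\overline{\{y\}}$ is not an LC center, then $x\mapsto\Phi^\omega_q(hx)$ is persistent for some $q$ and some $h\in\m_y$.
\end{enumerate}
\end{theorem}

\begin{proof}
Persistence implies log canonicity by Lemma \ref{ideal}. If the remaining assertions fail, there is a sequence of LC counterexamples with $p_i\to\infty$. We may assume that their dimension and multiplicity are constant. By Lemma \ref{limit} and Proposition \ref{place}, the map $x\mapsto\Phi^{\omega_i}_q(\psi^{(q-1)\gamma}x)$ is persistent for almost all $i$. Hence so is $\Phi^{\omega_i}_q$. If $\gamma=0$, then $\overline{\{y_i\}}$ is an LC center. If $\gamma>0$, then (2) holds with $h=\psi^{(q-1)\gamma}$. Either way we have a contradiction.
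\end{proof}

The next statement would be immediate if we had log resolutions.

\begin{corollary}\label{uniform}
Let $p>p_0(n,e,N)$, and let $(X,\Delta)$ be an affine LC pair with $N(K_X+\Delta)\sim0$. Let $\mathfrak c\neq0$ be an ideal whose zero set contains no LC center. Assume that the pair has type $(n,e,N)$ at every point of this set. Then there is an $\epsilon>0$ such that
\begin{equation}\label{ineq}
A_\Delta(w)\geq\epsilon\,w(\mathfrak c)
\end{equation}
for every divisorial valuation $w$ centered on $X$.
\end{corollary}

\begin{proof}
Otherwise there are $w_j$ with $w_j(\mathfrak c)>jA_\Delta(w_j)$. Let $\Q^*$ be the ultrapower of $\Q$, and let $\Gamma\subset\Q^*$ be the convex subgroup generated by $(A_\Delta(w_j))_j$. The $w_j$ define a valuation $\bar w$ of $k(X)$ with values in $\Q^*/\Gamma$, and $\bar w(\mathfrak c)>0$. Choose $\omega$ with $\dv\omega=-N\Delta$. By \eqref{basic} we have $\bar w(\Phi^\omega_q(x))\geq\bar w(x)/q$ for all $x$ and all $q\equiv 1\bmod N$.

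Let $\OO$ be the valuation ring of $\bar w$, and let $y$ be its center. Then $y$ lies in the zero set of $\mathfrak c$. By Theorem \ref{criterion}(2) and Lemma \ref{ideal}, there are a local \'etale extension $R'$ of $R=\OO_{X,y}$, a nonzero ideal $J\subset R'$ and an element $h\in\m_y$ with $J\subset\Phi(hJ^q)$, where $\Phi=\Phi_q^\omega$.

Let $\OO'$ be a localization of $\OO\otimes_RR'$ that dominates both factors. It is local \'etale over $\OO$, so it is a valuation ring. Write $J\OO'=a\OO'$, with $a\neq0$. Then
\[
a\in\Phi(ha^q\OO')=a\,\Phi(h\OO)\,\OO'.
\]
But $\bar w(h)>0$, so $\Phi(h\OO)$ lies in the maximal ideal of $\OO$. This is a contradiction.
\end{proof}

\section{Adjunction Formula}
We first prove a canonical bundle formula for the places of Proposition \ref{place}, and then the main theorem. For a finite set or a finite dimensional $k$-space $G$ of rational functions, put $u(G)=\min_{g\in G}u(g)$.

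\begin{theorem}[Canonical Bundle Formula]\label{cbf}
Let $K$ be the ultraproduct of the $K_i$, and let $(F,\theta)$ be a Calabi--Yau model of weight $N$ over $K$. There are a finite extension $K'/K$, a component $F'$ of $F_{K'}$ and an integer $m>0$, such that the following holds for almost all $i$.

Let $\eta$ be a volume form on $K'_i$, and put $\tilde\theta=\eta^N\wedge\theta_i$. There is a nonempty finite set $G'\subset K_i'^{\times}$ such that, for every divisorial valuation $u$ of $K'_i$, the number
\[
a(u)=A_\eta(u)-u(G')/m
\]
has these properties.
\begin{enumerate}
\item It is the minimum of $A_{\tilde\theta}(w)$ over the divisorial valuations $w$ of $K'_i(F'_i)$ that extend $u$.
\item Let $\OO$ be the valuation ring of $u$ and $s$ a uniformizer. Assume that $u(s)=1$ and $q\equiv1\bmod Nm$. Then some nonzero finite $\OO$-module $V\subset K'_i(F'_i)$ satisfies $V\subset\Phi^{\tilde\theta}_q(s^{(q-1)a(u)}V^q)$.
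\end{enumerate}
\end{theorem}

\begin{proof}
Let $F'$ be a component of $F_{\bar K}$. The pair $(F',\theta)$ is defined over a subfield $K_0\subset\bar K$ that is finitely generated over $\bar\Q$. So it is the generic fiber of an LC-trivial fibration over a projective model $T$ of $K_0$. By definition, the moduli b-divisor $M$ of this fibration has the coefficients
\begin{equation}\label{moduli}
u(M)=\min_{w|u}A_{\eta^N\wedge\theta}(w)-A_\eta(u),
\end{equation}
where $u$ is a divisorial valuation of $K_0$ and $\eta$ is any volume form on $K_0$.

By \cite[Theorem 1.5]{BFMT25}, the moduli part of an LC-trivial fibration in characteristic $0$ is b-semiample if the boundary is effective on the generic fiber. So we may assume that $M$ descends to $T$, and that $\OO_T(mM)$ is a line bundle generated by a finite set $G'$ of nonzero rational functions.

The moduli part commutes with alterations of $T$. By semistable reduction over higher dimensional bases, in the version with a marked closed subset \cite{ALT18}, we may therefore assume that $F'$ is birational to the generic fiber of a projective semistable morphism $f:(Y,\Sigma)\to(T,\Sigma_T)$. This means that both pairs are log smooth and that, in suitable \'etale coordinates, each coordinate of $T$ pulls back to a product of distinct coordinates of $Y$, no variable occurring twice. We may also assume that $\Sigma$ contains the support of $\dv\theta$ on the generic fiber.

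Regard $\theta$ as a rational section of the $N$-th power of the line bundle $\mathcal L=\omega_Y(\Sigma)\otimes f^*\omega_T(\Sigma_T)^{-1}$, and write its divisor as $N(f^*M+Z)$. Choose a dense open set $T^0\subset T\setminus\Sigma_T$ on which the elements of $G'$ are units, and over which the fibers are geometrically integral and not contained in $\Supp Z$.

Consider a point of $T^0$ with values in a function field. Let $\eta$ be a volume form on this field, and let $u$ be a divisorial valuation of it, with ring $\OO$ and uniformizer $s$, where $u(s)=1$. The point extends to a map $\Spec\OO\to T$. Let $Y_u$ and $Z_u$ be the pullbacks of $Y$ and $Z$. Let $\Sigma_u$ be the sum of the special fiber and the pullback of the horizontal part of $\Sigma$.

\'Etale locally, $Y_u$ is given by equations $\prod_{j\in J_l}z_j=s^{n_l}$ with disjoint sets $J_l$. So the special fiber is reduced, $(Y_u,\Sigma_u)$ is toroidal, and $\omega_{Y_u}(\Sigma_u)$ is the tensor product of the pullbacks of $\mathcal L$ and $s^{-1}\omega_\OO$. Put $a(u)=A_\eta(u)-u(G')/m$ and $\tilde\theta=\eta^N\wedge\theta$. Then
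\begin{equation}\label{divisor}
\dv\tilde\theta+N\Sigma_u=N\big(Z_u+a(u)\dv s\big).
\end{equation}
Consequently, for every divisorial valuation $w$ extending $u$,
\begin{equation}\label{formula}
A_{\tilde\theta}(w)=a(u)+A_{\Sigma_u}(w)+w(Z_u),\qquad\text{where }A_{\Sigma_u}(w)\geq0.
\end{equation}

We apply this first to the generic point of $T$. There \eqref{moduli} says that $a(u)$ is the minimum of the left side of \eqref{formula}. The horizontal part of $Z$ is effective, because the generic fiber is LC. Since $f$ is flat, every vertical prime divisor is a component of the special fiber of some $Y_u$. Hence $Z\geq0$. Next, let $t$ be a non-generic point of $T$, and choose $u$ centered at $t$. A minimizing $w$ has $w(Z_u)=0$, so the fiber over $t$ is not contained in $\Supp Z$. Thus $Y\setminus\Supp Z\to T$ is surjective.

Now spread all these data out over a localization of a ring of algebraic integers. We do so keeping the semistable charts, the generation of $mM$ by $G'$, the properties of $T^0$, and these two properties of $Z$. The inclusion $K_0\subset\bar K$ is a $\bar K$-point of $T^0$. This point, and the birational map from its fiber to $F'$, are defined over a finite extension $K'$ of $K$. So for almost all $i$ we get a $K'_i$-point of $T^0$ whose fiber is birational to $F'_i$, compatibly with $\theta_i$.

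Formulas \eqref{divisor} and \eqref{formula} hold for this point. Their proof is a base change, and it does not need the map to $T$ to be dominant or separable. Since $Z_u\geq0$, we have $A_{\tilde\theta}(w)\geq a(u)$. Equality holds for a component of the special fiber that is not contained in $\Supp Z_u$. This proves (1). For (2), apply Lemma \ref{toric} to the form $\tilde\theta^m/s^{Nma(u)}$ on $Y_u$, using \eqref{divisor}.
\end{proof}

\begin{theorem}\label{adjunction}
Given $n,e,N$, there is a number $p_0$ with the following property. Let $(X,\Delta)$ be a pair in characteristic $p>p_0$. Let $W$ be an LC center at whose generic point the pair has type $(n,e,N)$.
\begin{enumerate}
\item There are a $\Q$-divisor $B_W\geq0$ on $W^\nu$ and a b-semiample b-divisor $\mathbf M$, with trace $M_W$, such that
\[
(K_X+\Delta)|_{W^\nu}\sim_\Q K_{W^\nu}+B_W+M_W.
\]
If $(X,\Delta)$ is LC, then the generalized pair $(W^\nu,B_W+\mathbf M)$ is LC. If moreover $W$ is minimal, then it is KLT.
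\item If $(X,\Delta)$ is LC and has type $(n,e,N)$ at every point of $W$, and $W$ is minimal, then $(W^\nu,B_W+M'_W)$ is KLT for some effective $M'_W\sim_\Q M_W$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $\dim W>0$. From now on $K$ denotes $k(W)$. Choose a form $\omega$ of weight $N$ with $\dv\omega=-N\Delta$ near the generic point of $W$, and put $D=\frac1N\dv\omega+\Delta$. Then $D\sim_\Q K_X+\Delta$, the support of $D$ does not contain $W$, and $A_\Delta(w)=A_\omega(w)-w(D)$. Let $D_W$ be the pullback of $D$ to $W^\nu$.

\medskip
\textbf{Step 1:} \emph{Choice of an LC place.} We claim that for $p>p_0(n,e,N)$ there are
\begin{itemize}
\item an LC place $v$ with center $W$, residue field $\kappa$ and residue form $\theta$,
\item an extension $K'/K$ of degree $\delta<p$ and a compositum $\kappa'=\kappa K'$,
\item a volume form $\eta$ on $K$, a finite set $G'\subset K'^\times$ and an integer $m$ prime to $p$,
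\end{itemize}
such that conclusions (1) and (2) of Theorem \ref{cbf} hold for $(\kappa',\theta)$ over $K'$.

If not, take a sequence of counterexamples with $p_i\to\infty$ and with constant codimension and multiplicity. Apply Lemma \ref{limit} and Proposition \ref{place} at the generic points of the $W_i$. The pair $(X_i,\Delta'_i)$ is LC there, and $W_i$ is an LC center of $(X_i,\Delta_i)$. Hence $\gamma=0$, and we can take $N'=N$. Apply Theorem \ref{cbf} to the resulting Calabi--Yau model. Let $\kappa'_i$ be a compositum of $\kappa(v_i)$ and $K'_i(F'_i)$ over $K_i(F_i)$. It has degree at most $e<p_i$ over $K'_i(F'_i)$. So both conclusions pass to $\kappa'_i$, the first by \eqref{tame}. This contradiction proves the claim.

\medskip
\textbf{Step 2:} \emph{The divisorial and moduli parts.} Let $u$ be a divisorial valuation of $K$, and extend it to $\bar K$. The embeddings of $K'$ into $\bar K$ give extensions $u_1,\dots,u_\delta$ of $u$ to $K'$. Put
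\[
b(u)=\frac1\delta\sum_{l=1}^\delta a(u_l)-u(D_W).
\]
Let $G\subset K$ be the $k$-span of the coefficients of the polynomial $\operatorname{Norm}_{K'/K}(\sum_{g\in G'}g\,t_g)$, where the $t_g$ are variables. Put $m'=m\delta$. By Gauss's lemma and \eqref{tame},
\begin{equation}\label{b}
b(u)=A_\eta(u)-u(D_W)-u(G)/m'.
\end{equation}

Define b-divisors $\mathbf B$ and $\mathbf M$ by giving each prime divisor $Q$ over $W$ the coefficients $1-b(\ord_Q)$ and $-\ord_Q(G)/m'$. Then $m'\mathbf M$ descends to a free divisor on the normalized graph of the map defined by $G$. By \eqref{b}, on every model $\dv\eta+\mathbf B+\mathbf M$ is the pullback of $D_W$. Taking traces $B_W$ and $M_W$ on $W^\nu$ gives the formula in (1). It also shows that $b$ is the generalized log discrepancy.

Let $u$ be centered on $W$, and choose $l$ with $a(u_l)$ minimal. By Step 1 and \eqref{tame}, we have $a(u_l)=A_\theta(w)$ for a divisorial valuation $w$ of $\kappa$ extending $u$. Let $X_0\subset X$ be an affine open set that meets the center of $u$ and on which a multiple of $D$ is principal. Let $h\in\OO(X_0)$ be nonzero on $W$, and let $I_W$ be the ideal of $W$.

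Apply Lemma \ref{easy}. Take $\Lambda$ to consist of $h$, an equation of that multiple of $D$, generators of the algebra $\OO(X_0)$, and generators of the ideals of $W$ and of the center of $u$. We get a divisorial valuation $\tilde w$, centered on $X_0$ inside the center of $u$, such that
\begin{equation}\label{compare}
b(u)\geq A_\Delta(\tilde w),\qquad \tilde w\big(I_W+(h)\big)=u(h).
\end{equation}
If $(X,\Delta)$ is LC, it follows that $b(u)\geq0$. The center of $\tilde w$ is a proper subvariety of $W$, so $b(u)>0$ if $W$ is also minimal.

\medskip
\textbf{Step 3:} \emph{$B_W$ is effective.} Let $Q$ be a prime divisor on $W^\nu$, with local ring $\OO_Q$. Let $\OO$ be a valuation ring of $K'$ over $\OO_Q$, with ramification index $\rho$, uniformizer $s$ and valuation $u'$, where $u'(s)=1$. To prove that $b(\ord_Q)\leq1$, it is enough to show that
\begin{equation}\label{effective}
a(u')-u'(D_W)\leq\rho.
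\end{equation}

Let $R$ be the local ring of $X$ at the generic point of the image of $Q$, and put $S=R/I_W$. Write $lD=\dv\tau$ on $\Spec R$, with $l>0$. Choose $h_0\in R\setminus I_W$ with $\dv h_0\geq lD$. For $q\equiv1\bmod Nm$, put $j=\lfloor(q-1)/l\rfloor$. Then $\dv(h_0\tau^j)\geq(q-1)D$. Since $\Delta\geq0$, we get from \eqref{basic} that
\[
\Phi^\omega_q(h_0\tau^jR)\subset R.
\]
For $0\neq h\in R$, let $\Gamma_h\subset\kappa$ be the set of residues of the $x/h$ with $x\in R$ and $v(x)\geq v(h)$. It is a finite $S$-module, and every finite subset of $\kappa$ lies in some $\Gamma_h$. Since $h_0$ and $\tau$ are units for $v$,
\begin{equation}\label{closed}
\Phi^\theta_q(h_0\tau^j\,\Gamma_h^q)\subset\Gamma_h.
\end{equation}

We now pass from $S$ to $\OO$. Write $\OO^{(q)}$ for the subring of $q$-th powers. Let $h_1\neq0$ lie in the conductor of the normalization of $S$. Denominators can be made into $q$-th powers, so $h_1\OO_Q\subset S\cdot\OO^{(q)}$.

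Since $\delta<p$, the ring $\OO$ is a localization of $\OO_Q[y]$, for a primitive element $y$ of $K'/K$ that is integral over $\OO_Q$. Its minimal polynomial $f$ satisfies $u'(f'(y))=\rho-1$. The trace duals of $\OO_Q[y]$ and $\OO_Q[y^q]$ are $f'(y)^{-1}\OO_Q[y]$ and $f'(y)^{-q}\OO_Q[y^q]$, and the first lies in the second. Hence $f'(y)^{q-1}\OO\subset\OO_Q\cdot\OO^{(q)}$.

Put $\lambda=h_0h_1\tau^jf'(y)^{q-1}$ and $\Gamma'_h=\OO\,\Gamma_h\subset\kappa'$. These inclusions and \eqref{closed} give, for every $h$,
\[
\Phi^\theta_q\big(\lambda\,(\Gamma'_h)^q\big)\subset\Gamma'_h.
\]
Moreover $u'(\lambda)=(q-1)(u'(D_W)+\rho-1)+O(1)$ as $q\to\infty$.

Suppose that \eqref{effective} fails. Then we can fix $q$ so large that $(q-1)a(u')\geq u'(\lambda)+q$. Let $V$ be as in Theorem \ref{cbf}(2). Since $\kappa'=\kappa K'$, there are $h$ and an integer $r$ with $V\subset s^r\Gamma'_h$. But then
\[
V\subset\Phi^\theta_q\big(s^{(q-1)a(u')+qr}(\Gamma'_h)^q\big)\subset s^{r+1}\Gamma'_h.
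\]
Repeating this argument, we find that $V\subset s^r\Gamma'_h$ for all $r$. As $\Gamma'_h$ is a finite $\OO$-module, we get $V=0$, a contradiction. This completes the proof of (1).

\medskip
\textbf{Step 4:} \emph{A KLT representative.} Assume the hypotheses of (2). We claim that there is a constant $C$ such that
\begin{equation}\label{bertini}
u(g)-u(G)\leq C\,b(u)
\end{equation}
for all $0\neq g\in G$ and all divisorial valuations $u$ centered on $W$. It suffices to prove this over the members $X_0$ of a finite cover of $W$ by small affine open subsets of $X$. Let $U\subset W^\nu$ be the preimage of $X_0$, and choose a finite separable surjection $t:U\to\A^d$.

A nonzero polynomial $\sigma(t)$ of degree at most $C_1\geq1$ satisfies $u(\sigma)\leq C_1A_{dt}(u)$. Indeed, if $jC_1<q$, then $\Phi^{dt}_q$ maps a monomial multiple of $\sigma^j$ to a nonzero constant. So \eqref{basic} gives $j\,u(\sigma)\leq(q-1)A_{dt}(u)$, and we let $q\to\infty$.

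Choose $g_0\neq0$ with $g_0G\subset\OO(U)$. The norms to $\A^d$ of the elements of $g_0G$ have degree bounded by some $C_1$. Therefore
\[
u(g)-u(G)\leq u(g_0g)\leq u\big(\operatorname{Norm}(g_0g)\big)\leq C_1A_{dt}(u).
\]
By \eqref{b},
\[
A_{dt}(u)-b(u)=u(dt/\eta)+u(D_W)+u(G)/m'.
\]
The right side is at most $u(h)$, for a fixed $h\in\OO(X_0)$ that is nonzero on $W$. Since $W$ is minimal, the zero set of $\mathfrak c=I_W+(h)$ contains no LC center. So \eqref{ineq} and \eqref{compare} give $b(u)\geq\epsilon\,u(h)$. This proves \eqref{bertini}.

Let $n_0=\dim_kG$. Choose $r>\max\{n_0,Cn_0\}$ and $g_1,\dots,g_r\in G$ such that any $n_0$ of them form a basis. Put
\[
M'_W=M_W+\frac1{rm'}\sum_{l=1}^r\dv g_l\geq0.
\]
For each $u$, fewer than $n_0$ of the $g_l$ have $u(g_l)>u(G)$. So the log discrepancy of $(W^\nu,B_W+M'_W)$ at $u$ is
\[
b(u)-\frac1{rm'}\sum_l\big(u(g_l)-u(G)\big)\geq\Big(1-\frac{Cn_0}{r}\Big)b(u)>0.\qedhere
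\]
\end{proof}

\begin{corollary}\label{smooth}
Given $n$ and a DCC set $I\subset[0,1]\cap\Q$, there is a number $p_0$ with the following property. Let $(X,\Delta)$ be an LC pair in characteristic $p>p_0$, with $X$ smooth of dimension $n$ and the coefficients of $\Delta$ in $I$. If $W$ is a minimal LC center, then $(K_X+\Delta)|_{W^\nu}\sim_\Q K_{W^\nu}+\Delta_W$ for a KLT pair $(W^\nu,\Delta_W)$.
\end{corollary}

\begin{proof}
Locally write $\Delta=\Delta'+\Delta''$ as in Lemma \ref{dcc} below. No LC center lies in $\Supp\Delta''$, so the pair has type $(n,1,N)$ at the generic point of $W$. Moreover
\[
A_{\Delta'}\geq A_\Delta\geq\frac{\epsilon}{1+\epsilon}A_{\Delta'}.
\]
Hence $\Delta$ and $\Delta'$ have the same LC centers, and \eqref{ineq} for $\Delta'$ implies \eqref{ineq} for $\Delta$. The proof of Theorem \ref{adjunction}(2) used the type at the other points of $W$ only through \eqref{ineq}. So it applies here.
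\end{proof}

\begin{lemma}\label{dcc}
Given $n$ and $I$, there are $N$ and $p_1$ with the following property. Let $(X,\Delta)$ be an LC pair with $X$ smooth of dimension $n$ and coefficients in $I$, and let $p>p_1$. Then near each closed point we can write $\Delta=\Delta'+\Delta''$, where $\Delta',\Delta''\geq0$, the divisor $N\Delta'$ is integral, and $(X,\Delta+\epsilon\Delta'')$ is LC for some $\epsilon>0$.
\end{lemma}

\begin{proof}
Otherwise there are pairs $(X_i,\Delta_i)$ with $p_i>i$, and closed points $y_i$, at which the assertion fails for $N=i!$. Write $\Delta_i=\sum_{j=1}^ra_{ij}D_{ij}$ near $y_i$, where the $D_{ij}$ are the components through $y_i$. The $a_{ij}$ are bounded away from $0$ and $\operatorname{mult}_{y_i}\Delta_i\leq n$. So $r$ and the multiplicities of the $D_{ij}$ are bounded. After passing to a subsequence, $r$ is constant, and each sequence $(a_{ij})_i$ is constant or strictly increasing, with limit $a_j$.

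Local equations of the $D_{ij}$ have nonzero limits $f_j$. Let $\Pi$ be the rational polytope of all $b\in\R^r_{\geq0}$ for which $\sum b_j\dv f_j$ is LC. For a divisorial valuation $u$ over the origin, we have $\sum_ja_{ij}u(f_j)\leq A(u)$ for almost all $i$. Hence $(a_j)\in\Pi$.

For each vertex $b$ of $\Pi$, the sequence $(X_i,\sum b_jD_{ij})$ has an LC limit. By Proposition \ref{place}(3) and convexity, $(X_i,\sum a_jD_{ij})$ is LC near $y_i$ for almost all $i$. Let $\Delta'_i$ be the part of $\Delta_i$ whose coefficients are constant in $i$. This gives the required decomposition for almost all $i$, a contradiction.
\end{proof}

Finally, we show that $p_0$ has to depend on all three invariants. The first example adapts Raynaud's construction \cite{Ray78}. The second uses a wild quotient singularity of the kind studied in \cite{Yas14}.

\begin{example}[Index and dimension]\label{ex1}
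Let $p\geq3$, and let $C$ be the smooth projective model of the curve $y^p-y=x^{2p-1}$. Then $\dv(dx)=2p(p-2)\cdot\infty$. So $C$ is covered by open sets with functions $z$ such that $dz$ generates $\omega_C$, with transitions $z'=\alpha^pz+\beta^p$.

Let $W=C^r$, where $1\leq r\leq p-1$. The functions $1,z_1,\dots,z_r$ form local bases of a subbundle $\mathcal V$ of the Frobenius pushforward of $\OO_W$, and $(\det\mathcal V)^p\cong\omega_W$. On the total space $X$ of $\mathcal V$, the expression
\[
f=x_0^p+z_1x_1^p+\dots+z_rx_r^p
\]
defines a global function. Put $\Delta=\frac{r+1}p\dv f$.

The blow-up of the zero section $W$ is a log resolution, because $\partial f/\partial z_j=x_j^p$. Its exceptional divisor has log discrepancy $0$. So $(X,\Delta)$ is LC and $W$ is a minimal LC center. But
\[
(K_X+\Delta)|_W-K_W\sim_\Q-\det\mathcal V\sim_\Q-\tfrac1pK_W
\]
is anti-ample, so Theorem \ref{adjunction}(1) fails for this pair. It has type $(3,1,p)$ if $r=1$, and type $(2p-1,1,1)$ if $r=p-1$.
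\end{example}

\begin{example}[Multiplicity]\label{ex2}
Let $p\geq5$, and let $H=\mathbb Z/p$ act by translations on an ordinary elliptic curve $E$. Let $S$ be the cone over $E$ defined by the pullback of a line bundle of degree $1$ on $E/H$. Let $H$ act on $\A^4$, with coordinates $x_1,x_2,y_1,y_2$, by $y_j\mapsto y_j+x_j$. Put $X=(S\times\A^4)/H$.

The action is free in codimension $1$ and preserves the natural volume form, so $K_X\sim0$. Let $\tilde S\to S$ be the minimal resolution. Then $H$ acts freely on $\tilde S\times\A^4$. The quotient is a log resolution of $X$ with one exceptional divisor, whose log discrepancy is $0$. So $X$ is LC, and its only LC center is $W=\A^4/H$.

We have $K_W\sim0$. On the blow-up of $x_1=x_2=0$, the quotient has a chart with coordinates
\[
x_1,\quad t=x_2/x_1,\quad z_1=y_1^p-x_1^{p-1}y_1,\quad z_2=y_2-ty_1.
\]
In this chart the generator of $\omega_W$ is $\pm x_1^{2-p}\,dx_1\wedge dt\wedge dz_1\wedge dz_2$. The divisor $x_1=0$ therefore has log discrepancy $3-p<0$, and no boundary makes $W$ log canonical. So Theorem \ref{adjunction}(2) fails with $n=6$ and $N=1$, for every $p\geq5$, if the multiplicity is not bounded.
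\end{example}

\end{document}
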